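\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\Y}{\mathrm{Y}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\DY}{\mathrm{DY}}
\newcommand{\Sr}{\mathrm{S}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Ys}{\mathsf{Y}}
\newcommand{\As}{\mathsf{A}}
\newcommand{\Ss}{\mathsf{S}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\di}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
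\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cri}{\mathrm{cri}}
\newcommand{\arb}{\,\cdot\,}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{\Large\bf Center of the quantum affine vertex algebra\\
for an arbitrary simple Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the Etingof--Kazhdan quantum vertex algebra of the double Yangian for every
simple Lie algebra and determine its center at every level. At the critical level the center
is a flat commutative deformation of the Feigin--Frenkel center, with algebraically independent
topological generators built from the fundamental transfer matrices. This was previously known
in types $A$ and $B$. We also identify the center with a deformation of the classical
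$\Wc$-algebra of the Langlands dual Lie algebra, and we determine the center of the completed
double Yangian.
\end{abstract}

\section{Introduction}

Let $\g$ be a complex simple Lie algebra of rank $n$ with dual Coxeter number $\ka$.
The theorem of B.~Feigin and E.~Frenkel~\cite{ff} on the affine vertex algebra $V_c(\g)$
at the critical level $c=-\ka$ has three parts; see \cite{f}. First, its center $\z(\wh\g)$
is freely generated by $n$ Segal--Sugawara vectors and their derivatives. Second,
a Harish-Chandra map identifies $\z(\wh\g)$ with the classical $\Wc$-algebra of the Langlands
dual Lie algebra ${}^L\g$. Third, the Laurent coefficients of the corresponding fields
topologically generate the center of the completed enveloping algebra of $\wh\g$.

P.~Etingof and D.~Kazhdan~\cite{ek} deformed $V_c(\mathfrak{sl}_N)$ to a quantum vertex algebra
and noted that their construction can be extended to any $\g$.
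N.~Jing, S.~Ko\v{z}i\'c, A.~Molev and F.~Yang~\cite{jkmy} defined the center of a quantum vertex
algebra and proved a quantum version of the first part of the theorem for the double Yangian
of $\mathfrak{gl}_N$. The trigonometric $R$-matrix of type $A$ was treated in \cite{km}.
M.~Butorac, N.~Jing and S.~Ko\v{z}i\'c~\cite{bjk} constructed the quantum vertex algebras for the
rational $R$-matrices of types $B$, $C$ and $D$. They found the whole center in type $B$ and
proper subalgebras of it in types $C$ and $D$; see also \cite[Sec.~2]{bk}. These papers rely on
fusion procedures. To our knowledge, the center has remained undetermined in types
$C$, $D$, $E$, $F$ and $G$.

Here we prove quantum versions of all three parts for every $\g$. We define the quantum
affine vertex algebra $\Vc_c(\g)$ by means of the universal $R$-matrix of the Yangian
(Theorem~\ref{thm:qva}). Our main result, Theorem~\ref{thm:main}, states that its center at
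the critical level is the commutative algebra
\[
\z\big(\Vc_{-\ka}(\g)\big)=\CC\big[D^r\Phi_i\mid i=1,\dots,n,\ r\geqslant 0\big][[h]],
\]
where $D$ is the translation operator and the $\Phi_i$ deform a complete set of
Segal--Sugawara vectors. At all other levels the center is trivial.

We then show that the critical level center is isomorphic to the joint kernel of difference
screening operators (Theorem~\ref{thm:hc}). This is a Yangian form of an expectation of
E.~Frenkel and N.~Reshetikhin~\cite{fr}. It gives closed formulas for a full set of generators
in type $C$ and, in combination with the main theorem, completes the description of the center
as a deformed $\Wc$-algebra. We also give a closed formula for the Pfaffian generator in
type $D$. Finally, we determine the center of the completed double Yangian
(Theorem~\ref{thm:dycenter}). Central elements of this algebra were constructed
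in \cite{jkmy}, \cite{bjk} and \cite{yj}, but we are not aware of an earlier description of its
whole center, even in type $A$.

The proof replaces fusion by two observations. The dual Yangian consists of linear functionals
on the Yangian, and the central elements at the critical level are exactly the functionals
which vanish on commutators. So every finite-dimensional representation gives central elements,
as in the work of N.~Reshetikhin and M.~Semenov-Tian-Shansky~\cite{rs} and of J.~Ding and
P.~Etingof~\cite{de} on quantum affine algebras. The difficulty is to find combinations of them
which are divisible by sufficiently high powers of $h$. The second observation is that each
obstruction to such a division is an invariant of smaller weight, which can be removed by
induction. The idea of comparing two classical limits of the fundamental transfer matrices is due
to A.~Ilin and L.~Rybnikov~\cite{ir}, who used it to recover the Gaudin subalgebra from a Bethe
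subalgebra of the Yangian. The passage from Yangian characters to classical $\Wc$-algebras
follows A.~Molev and E.~Mukhin~\cite{mm1}, \cite{mm2}. Our model of the dual Yangian is that
of C.~Wendlandt~\cite{w}. Related quantum vertex algebras appear in \cite{an} for cotangent Lie
algebras and in \cite{kl} in the Drinfeld presentation.

In the exceptional types our generators are given by a finite recursion, and we have no closed
formula for them. We do not consider trigonometric or elliptic $R$-matrices.

\section{Vacuum module for the double Yangian}
\label{sec:dy}

Normalize the invariant form on $\g$ so that the long roots have squared length $2$, and use it
to identify a Cartan subalgebra $\h$ with $\h^*$. Let $\al_i$ and $\omega_i$ be the simple roots
and the fundamental weights, and put $d_i=(\al_i,\al_i)/2$ and $\al_i^\vee=\al_i/d_i$.
For an orthonormal basis $x_a$ of $\g$ set $\Omega=\sum_a x_a\ot x_a$. We write $x[r]=xt^r$,
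$\g_-=t^{-1}\g[t^{-1}]$ and $\h_-=t^{-1}\h[t^{-1}]$. The enveloping algebra $\U_c(\wh\g)$
at the level $c\in\CC$ has the relations
$[x[r],x'[s]]=[x,x'][r+s]+c\,r\,\delta_{r,-s}(x,x')$.

A bar denotes reduction modulo $h$. A submodule $X$ of a topologically free $\CC[[h]]$-module $V$
is {\em saturated} if $hv\in X$ implies $v\in X$. A closed saturated submodule is topologically
free, and $X/hX$ embeds in $V/hV$. A map of topologically free modules is bijective if it is
bijective modulo $h$.

\subsection{Yangian and dual Yangian for $\g$}

The {\em Yangian} $\Y=\Y(\g)$ of Drinfeld \cite{d1} is a graded Hopf algebra, free over $\CC[h]$
with $\deg h=1$, such that $\Y/h\Y=\U(\g[t])$. It is generated by the primitive elements
$x\in\g$ of degree $0$ and by lifts $J(x)$ of $x[1]$ of degree $1$. To match the signs
of \cite{jkmy} we use the coproduct opposite to that of \cite{d1}:
\begin{equation}\label{copr}
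\Delta J(x)=J(x)\ot 1+1\ot J(x)-\tfrac{h}{2}\,[x\ot 1,\Omega],\qquad
S J(x)=-J(x)-\tfrac{h\ka}{2}\,x.
\end{equation}
The counit is $\epsilon$, and we use the notation $\Delta y=\sum y_{(1)}\ot y_{(2)}$.
The Hopf automorphisms $\tau_z$ fix $\g$ and send $J(x)$ to $J(x)+zx$, so that
$S^2=\tau_{h\ka}$. The Cartan generators $\xi_{i,r}$ of \cite{d2} commute, have degree $r$ and
lift $\al_i[r]$. We put $\xi_i(v)=1+h\sum_{r\geqslant0}\xi_{i,r}v^{-r-1}$.

The {\em universal $R$-matrix} is a series $\Rc(z)\in 1+z^{-1}(\Y\ot\Y)[[z^{-1}]]$ whose
coefficient of $z^{-k}$ has degree $k$. It has the following properties;
see \cite{d1}, \cite{gtlw} and \cite[Sec.~3]{w}:
\begin{gather}
(\Delta\ot1)\Rc(z)=\Rc_{13}(z)\Rc_{23}(z),\qquad
(1\ot\Delta)\Rc(z)=\Rc_{13}(z)\Rc_{12}(z),\label{R1}\\
\Rc(z)\,(\tau_z\ot1)\Delta(y)=(\tau_z\ot1)\Delta^{\rm op}(y)\,\Rc(z),\qquad y\in\Y,\label{R2}\\
(\tau_u\ot\tau_v)\Rc(z)=\Rc(z+u-v),\qquad \Rc_{21}(-z)=\Rc(z)^{-1},\label{R3}\\
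h^{-1}\big(\Rc(z)-1\big)\equiv-\Omega/(z+t_1-t_2)\mod h,\label{R4}
\end{gather}
where $t_1,t_2$ are the loop variables of the two factors. These properties imply the
Yang--Baxter equation and the relation $(S\ot1)\Rc(z)=\Rc(z)^{-1}$.

The {\em Drinfeld--Gavarini dual} $\Y'$ consists of the $b\in\Y$ such that
$(1-\epsilon)^{\ot k}\Delta^{(k)}b\in h^k\Y^{\ot k}$ for all $k$, where $\Delta^{(k)}$ is
the iterated coproduct. It is a graded Hopf subalgebra which is commutative modulo $h$.
By \cite[Appendix~A]{ft}, there are homogeneous elements $y_\nu\in\ker\epsilon$ which lift
a basis of $\g[t]$ and include the $\xi_{i,r}$, such that the ordered monomials $y^{\bf m}$
form a basis of $\Y$ and the elements $h^{|{\bf m}|}y^{\bf m}$ form a basis of $\Y'$.
Here $|{\bf m}|$ is the number of factors. We order the $y_\nu$ so that their degrees weakly
increase.

The algebra $\Y'$ contains $hx$ and $hJ(x)$, and it is stable under $\tau_z$ and $S^{\pm1}$.
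By \eqref{R1}, the map $(1-\epsilon)^{\ot k}\Delta^{(k)}\ot1$ sends $\Rc$ to
$(\Rc_{1,k+1}-1)\cdots(\Rc_{k,k+1}-1)$, which is divisible by $h^k$. Together with \eqref{R3}
this shows that
\begin{equation}\label{Rint}
\text{the coefficients of $\Rc(z)^{\pm1}$ belong to $\Y'\ot\Y$ and to $\Y\ot\Y'$.}
\end{equation}

The {\em dual Yangian} $\Y^+$ is the space of $\CC[h]$-linear maps $f:\Y'\to\CC[[h]]$ such that
$\langle f,b\rangle$ tends to $0$ in the $h$-adic topology when $b$ is homogeneous and
$\deg b\to\infty$. It is a topologically free algebra with the unit $\epsilon$ and the product
$\langle fg,b\rangle=\langle f\ot g,\Delta b\rangle$. We extend each $f\in\Y^+$ to a map
$\Y\to\CC((h))$, and we write $f(a\arb a')$ for the functional $b\mapsto\langle f,aba'\rangle$.
It belongs to $\Y^+$ if $a,a'\in\Y'$, and it tends to $0$ when $a,a'\in\Y'$ are homogeneous and
$\deg a+\deg a'\to\infty$.

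Let $\m$ be the augmentation ideal of the polynomial algebra $\Y'/h\Y'$. Division by $h$
identifies $\m/\m^2$ with $\g[t]$, whose graded dual is $\g_-$ under the residue pairing.
The algebra $\Y^+/h\Y^+$ is the graded dual of $\Y'/h\Y'$ and is thus identified with
$\U(\g_-)$; see \cite[Sec.~6]{w}. An element $\bar f$ has {\em degree} at most $k$ in the
canonical filtration of $\U(\g_-)$ if and only if it vanishes on $\m^{k+1}$. Its {\em symbol}
of degree $k$ is then the polynomial function $X\mapsto\langle\bar f,X^k\rangle/k!$ on $\g[t]$,
which is an element of $\Sr^k(\g_-)$.

We say that $f\in\Y^+$ has {\em weight} $k$ if $\langle f,b\rangle\in\CC\,h^{\deg b-k}$ for all
homogeneous $b$. Thus $h$ has weight $-1$, and $x[-r]\in\U(\g_-)$ has weight $r$. The formula
$\langle e^{zD}f,b\rangle=\langle f,\tau_zb\rangle$ defines a derivation $D$ of $\Y^+$.
It raises weights by $1$, and its classical limit is $x[-r]\mapsto r\,x[-r-1]$.

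Let $W$ be a finite-dimensional module over $\Y/(h-1)$. We make $W[h]$ a $\Y$-module by letting
a homogeneous element $y$ act as $h^{\deg y}$ times its image in $\Y/(h-1)$. The pullback of
this module by $\tau_u$ is denoted by $W(u)$. A {\em standard module} is a tensor product
$M=W^{(1)}(u_1)\ot\dots\ot W^{(k)}(u_k)$, whose {\em parameters} $u_i$ are independent variables.
In the corresponding representation $\rho_M$, a homogeneous element $y$ acts by a matrix
of homogeneous polynomials of degree $\deg y$ in $h$ and the parameters. Define
\[
\langle T_M^+,b\rangle=\rho_M(b),\qquad T_M^+(z)=e^{zD}T_M^+,\qquad
T_M(z)=(\rho_M\ot1)\Rc(z),
\]
and $R_{MN}(z)=(\rho_M\ot\rho_N)\Rc(z)$. We regard these matrices as power series in the
parameters, and by their {\em coefficients} we mean the coefficients of their entries. Those of
$T^+_M$ lie in $\Y^+$. Modulo any power of the ideal generated by $h$ and the parameters,
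$R_{MN}(z)$ is a polynomial in $z^{-1}$. We have $T^+_{M\ot N}=T^+_MT^+_N$ and
$T_{M\ot N}(z)=T_M(z)T_N(z)$.

For a single factor we write $T_W^+(u)$ and $T_W(u)$. Then
\begin{equation}\label{Tcl}
h^{-1}\big(T_W^+(u)-1\big)\equiv E^+(u),\qquad h^{-1}\big(T_W(u)-1\big)\equiv -E^-(u)\mod h,
\end{equation}
where $E^+(u)$ and $E^-(u)$ are the parts of $\sum_{a,r}\rho_W(x_a)\ot x_a[r]\,u^{-r-1}$
with $r<0$ and $r\geqslant0$, respectively.

\begin{lem}\label{lem:dense}
A closed saturated submodule of $\Y^+$ which contains the coefficients of all matrices $T_M^+$
coincides with $\Y^+$.
\end{lem}

\begin{proof}
It contains all products of coefficients of the matrices $h^{-1}(T_W^+(u)-1)$. By \eqref{Tcl},
these products span $\Y^+$ modulo $h$.
\end{proof}

\subsection{Double Yangian for $\g$}

Fix $c\in\CC$ and put $\sigma=\tau_{-hc}S^{-1}$. The rule
\begin{equation}\label{double}
y\,f=\sum f\big(\sigma(y_{(3)})\arb y_{(1)}\big)\,y_{(2)},\qquad y\in\Y,\quad f\in\Y^+,
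\end{equation}
makes $\Y^+[h^{-1}]\ot_{\CC[h]}\Y$ an algebra. Associativity holds, as for the usual Drinfeld
double, because $\sigma$ reverses both the product and the coproduct. For a standard module $N$,
the rule \eqref{double} gives
\begin{equation}\label{doubleT}
\sum\rho_N(\tau_{-hc}\,y_{(2)})\,y_{(1)}\,T_N^+=T_N^+\sum\rho_N(y_{(1)})\,y_{(2)}.
\end{equation}
Write $R=R_{MN}$. The following relations hold:
\begin{align}
R(z-w)\,T_M(z)\,T_N(w)&=T_N(w)\,T_M(z)\,R(z-w),\label{RTT}\\
R(z-w)\,T^+_M(z)\,T^+_N(w)&=T^+_N(w)\,T^+_M(z)\,R(z-w),\label{RTTp}\\
R(z-w+hc)\,T_M(z)\,T^+_N(w)&=T^+_N(w)\,T_M(z)\,R(z-w).\label{RTTm}
\end{align}
The first is the Yang--Baxter equation and the second is \eqref{R2}. They are valid for either
expansion of $R(z-w)$. The third, which is expanded in nonnegative powers of $w$, follows by
applying \eqref{doubleT} to the second tensor factor of $\Rc(z)$ and using \eqref{R1}.

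\begin{prop}\label{prop:dy}
The space $\DY_c=\Y^+\ot_{\CC[h]}\Y$ is a subalgebra, and $\DY_c/h\DY_c=\U_c(\wh\g)$.
\end{prop}

\begin{proof}
Consider the right action $b\triangleleft y=\sum\sigma(y_{(2)})\,b\,y_{(1)}$ of $\Y$ on itself.
Using \eqref{copr} and the identity $\sum_a x_a[x,x_a]=-\ka x$, we find that
$b\triangleleft x=[b,x]$ and
\[
b\triangleleft J(x)=[b,J(x)]+c\,hx\,b+\tfrac{\ka}{2}\,[hx,b]
+\tfrac12\sum_a[x_a,b]\,h[x,x_a].
\]
Since $\Y'$ is commutative modulo $h$ and contains $hx$ and $hJ(x)$, these operators preserve
$\Y'$. They are homogeneous, so the formula
\begin{equation}\label{action}
\langle y\cdot f,b\rangle=\langle f,b\triangleleft y\rangle
\end{equation}
defines an action of $\Y$ on $\Y^+$. Now \eqref{double} reads $xf=fx+x\cdot f$ and
\[
J(x)f=fJ(x)+J(x)\cdot f-\tfrac12\sum_a f(\arb h[x,x_a])\,x_a
+\tfrac12\sum_a f(hx_a\arb)\,[x,x_a].
\]
Hence $\DY_c$ is a subalgebra. Its classical limit is $\U(\g_-)\ot\U(\g[t])$ as a vector space,
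and the terms of order $h^2$ in \eqref{RTTm} give
\[
\big[E_1^-(z),E_2^+(w)\big]=\frac{[\Omega_{12},E_1^-(z)-E_2^+(w)]}{z-w}
+\frac{c\,\Omega_{12}}{(z-w)^2}.
\]
These are the commutation relations between $\g[t]$ and $\g_-$ in $\U_c(\wh\g)$.
\end{proof}

We call $\DY_c$ the {\em double Yangian at the level} $c$. Its {\em vacuum module} $\Vc_c(\g)$
is the quotient by the left ideal generated by $\ker\epsilon\subset\Y$. We identify it with
$\Y^+$, on which $\Y$ acts by \eqref{action}, and we denote the unit by $\vac$. The classical
limit of this module is $V_c(\g)$. By \eqref{action}, for each $f$ we have
\begin{equation}\label{smooth}
y\cdot f\to0\qquad\text{when $y$ is homogeneous and }\deg y\to\infty.
\end{equation}

\begin{remark}\label{rem:rtt}
Let $W$ be the vector representation for $\g=\mathfrak{sl}_N$. Then $R_{WW}(z)$ is the Yang
$R$-matrix normalized by crossing symmetry. So $T_W^+(u)$ and $T_W(u-hc/2)$ satisfy the relations
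of \cite[Sec.~4.1]{jkmy}. Their quantum determinants equal $1$, because every one-dimensional
$\Y$-module is trivial. The resulting map from the vacuum module of \cite{ek} to $\Vc_c(\g)$ is
bijective modulo $h$, and so it is an isomorphism. In the same way one recovers the vacuum modules
of \cite{bjk}, after rescaling $h$ in type $C$.
\end{remark}

\subsection{Invariants of the vacuum module}

Put $\Vc_\cri=\Vc_{-\ka}(\g)$. The space of invariants
\[
\z\big(\Vc_c(\g)\big)=\{f\in\Vc_c(\g)\mid y\cdot f=\epsilon(y)f\ \text{ for all }y\in\Y\}
\]
is closed and saturated. Hence its classical limit embeds in $V_c(\g)^{\g[t]}$. At the critical
level the latter space is the Feigin--Frenkel center $\z(\wh\g)$.

\begin{prop}\label{prop:trace}
An element $f\in\Y^+$ belongs to $\z(\Vc_\cri)$ if and only if
$\langle f,yb\rangle=\langle f,by\rangle$ for all $y,b\in\Y$. Moreover, $\z(\Vc_\cri)$ is a
commutative subalgebra of $\Y^+$ which is stable under $D$.
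\end{prop}

\begin{proof}
For $c=-\ka$ we have $\sigma=\tau_{h\ka}S^{-1}=S$. If $f$ is a trace, then
\[
\langle y\cdot f,b\rangle=\sum\langle f,b\,y_{(1)}S(y_{(2)})\rangle=\epsilon(y)\langle f,b\rangle.
\]
Conversely, if $f$ is invariant, then
\[
\langle f,yb\rangle=\sum\langle y_{(1)}\cdot f,\,y_{(2)}b\rangle
=\sum\langle f,S(y_{(2)})\,y_{(3)}\,b\,y_{(1)}\rangle=\langle f,by\rangle.
\]
The traces form a $D$-stable subalgebra because $\Delta$ and $\tau_z$ are homomorphisms.
If $f$ and $g$ are traces, then $f\ot g$ is a trace on $\Y\ot\Y$. By \eqref{R2}, it takes equal
values on $(\tau_z\ot1)\Delta(b)$ and $(\tau_z\ot1)\Delta^{\rm op}(b)$. Both values are
polynomials in $z$, and at $z=0$ we get $fg=gf$.
\end{proof}

In particular, the coefficients of $\tr T^+_M$ are invariants for every standard module $M$.
Let $W_i$ be the $i$-th {\em fundamental module}. This is the irreducible module over $\Y/(h-1)$
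with a highest vector on which $\xi_i(v)$ acts by $(v+d_i/2)/(v-d_i/2)$ and the other $\xi_j(v)$
act by $1$. It is finite-dimensional \cite{d2}. As a $\g$-module it has the weight $\omega_i$ with
multiplicity one, and all its other weights are lower. Introduce the {\em transfer matrices}
\[
\TT_i(u)=\tr T^+_{W_i}(u)=e^{uD}\,\TT_i,\qquad \TT_i=\TT_i(0).
\]

Let $P_1,\dots,P_n$ be homogeneous generators of $\CC[\g]^\g$, of degrees
$m_1\leqslant\dots\leqslant m_n$. We regard $P_i$ as the function $X\mapsto P_i(X(0))$ on
$\g[t]$. We will use the following result of classical invariant theory; see \cite{rt} and
\cite[Theorem~3.4.2]{f}:
\begin{equation}\label{jets}
\Sr(\g_-)^{\g[t]}\ \text{ is freely generated by the }\ D^rP_i,\qquad
i=1,\dots,n,\quad r\geqslant0.
\end{equation}
The element $D^rP_i$ has degree $m_i$ and weight $m_i+r$. The symbol of any element of
$\z(\wh\g)$ belongs to the algebra \eqref{jets}.

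\begin{thm}\label{thm:lift}
There exist elements $\Phi_1,\dots,\Phi_n\in\z(\Vc_\cri)$ such that $\ol\Phi_i$ has the symbol
$P_i$ and $h^{m_i}\Phi_i$ is a polynomial with complex coefficients in the elements
$(hD)^r\TT_j$.
\end{thm}

\begin{proof}
Let $B$ be the $\CC$-algebra generated by the $(hD)^r\TT_j$. It is stable under $hD$ and consists
of invariants of weight $0$. An element $f\in B$ takes complex values on $\U(\g)\subset\Y$, and so
it defines a formal power series on $\g$,
\[
\pi(f)(X)=\sum_{k\geqslant0}\langle f,X^k\rangle/k!.
\]
The elements of $\g$ are primitive and fixed by $\tau_z$. Therefore $\pi$ is a homomorphism and
$\pi(hDf)=0$.

Suppose that $f=h^kg$ with $g\in\Y^+$. Then $\bar g$ has weight $k$, and hence its degree is at
most $k$. A polynomial on $\g[t]$ of weight $k$ and degree $k$ depends only on $X(0)$, and
$\langle g,(hX)^k\rangle=\langle f,X^k\rangle$ for $X\in\g$. Thus
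\begin{equation}\label{symb}
\text{the symbol of $\bar g$ of degree $k$ is the component of $\pi(f)$ of degree $k$.}
\end{equation}

Let $G$ be the simply connected group of $\g$. The series $\pi(\TT_j)(X)=\tr_{W_j}e^X$ are the
expansions of the characters of the $G$-modules $W_j$. The highest weights of these modules are
the $\omega_j$, each with multiplicity one, so their characters generate $\CC[G]^G$
\cite[Ch.~VI, \S3.4]{b}. Taylor expansion at the identity up to a given order is a surjective map
of $G$-modules, and so it is surjective on invariants. Hence for each $i$ there is a polynomial
$f$ in $\TT_1,\dots,\TT_n$ such that
\begin{equation}\label{start}
\pi(f)=P_i+\text{terms of degree greater than $m_i$}.
\end{equation}

Assume that $\Phi_1,\dots,\Phi_{i-1}$ have been constructed. We will modify $f$ within $B$,
without changing $\pi(f)$, until it is divisible by $h^{m_i}$. Suppose that $f=h^kg$ with
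$g\in\Y^+$ and $0\leqslant k<m_i$. Then $\bar g$ is an element of $\z(\wh\g)$ of weight $k$.
By \eqref{symb} and \eqref{start}, either $\bar g=0$ or its degree $l$ is less than $k$.

In the second case, \eqref{jets} shows that the symbol of $\bar g$ is $q(D^rP_j)$, where $q$ is a
linear combination of monomials of weight $k$ and degree $l$. Only indices $j<i$ occur, because
$k<m_i$. Every monomial contains a factor with $r>0$, because $l<k$. Consequently, the element
\[
h^k\,q(D^r\Phi_j)=q\big((hD)^r\,h^{m_j}\Phi_j\big)
\]
belongs to $B$ and is annihilated by $\pi$. Subtracting it from $f$ lowers the degree of $\bar g$
and preserves \eqref{start}. After finitely many subtractions $\bar g=0$, which means that $f$ is
divisible by $h^{k+1}$.

Doing this for $k=0,\dots,m_i-1$, we obtain $f\in B\cap h^{m_i}\Y^+$ satisfying \eqref{start}.
The element $\Phi_i=h^{-m_i}f$ is invariant, and the symbol of $\ol\Phi_i$ is $P_i$ by
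\eqref{symb}.
\end{proof}

\section{Quantum affine vertex algebra}
\label{sec:qava}

\subsection{Vacuum module as a quantum vertex algebra}

For a topologically free module $V$, let $V_h((z))$ denote the space of series which have finitely
many negative powers of $z$ modulo each power of $h$. Tensor products of such modules are
$h$-adically completed. A {\em quantum vertex operator algebra} \cite{ek} consists of $V$,
a vector $\vac$, an operator $D$, a map $Y(z):V\ot V\to V_h((z))$, written as
$f\ot g\mapsto Y(f,z)g$, and a map $\Sc(z):V\ot V\to V\ot V\ot\CC((z))$ with
$\Sc(z)\equiv1$ modulo $h$. The axioms are as follows.
\begin{enumerate}
\item[(a)] $Y(\vac,z)=1$, \ $Y(f,z)\vac\in f+zV[[z]]$, \ $D\vac=0$ and $[D,Y(f,z)]=\di_zY(f,z)$.
\item[(b)] $\Sc$ satisfies the Yang--Baxter equation, $\Sc_{21}(z)=\Sc(-z)^{-1}$ and
$[D\ot1,\Sc(z)]=-\di_z\Sc(z)$.
\item[(c)] $\Sc(w)\,(Y(z)\ot1)=(Y(z)\ot1)\,\Sc_{23}(w)\,\Sc_{13}(w+z)$.
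\item[(d)] For $f,g\in V$ and $s\geqslant0$ there is $\ell$ such that the operators
\[
Y(z_1)\big(1\ot Y(z_2)\big)\big(\Sc(z_1-z_2)(f\ot g)\ot\arb\big)
\qquad\text{and}\qquad Y(g,z_2)\,Y(f,z_1)
\]
agree modulo $h^s$ after multiplication by $(z_1-z_2)^\ell$.
\end{enumerate}
These axioms imply weak associativity \cite[Proposition~1.4]{ek}, so such a $V$ is also a quantum
vertex algebra in the sense of \cite[Definition~3.1]{jkmy}.

Using \eqref{Rint}, write $\Rc(z)^{-1}=\sum_kz^{-k}\sum_ia_{ki}\ot b_{ki}$ with homogeneous
elements $a_{ki}\in\Y'$ and $b_{ki}\in\Y$ whose degrees add up to $k$. For $f\in\Y^+$ set
\begin{equation}\label{Ydef}
Y(f,z)=\sum_{k\geqslant0}z^{-k}\sum_i\big(e^{zD}f(\arb a_{ki})\big)\,b_{ki}.
\end{equation}
When $k$ is large, either $a_{ki}$ or $b_{ki}$ has large degree. So by \eqref{smooth} we have
$Y(f,z)g\in V_h((z))$ for all $g\in V=\Vc_c(\g)$. On the matrices $T_M^+$ this definition gives
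the quantum currents of \cite{rs} and \cite{ek},
\begin{equation}\label{current}
Y(T_M^+,z)=\Lc_M(z),\qquad \Lc_M(z)=T_M^+(z)\,T_M(z)^{-1}.
\end{equation}
Let $\Sc(z)$ be the action of $\Rc(z)$ on the $\Y\ot\Y$-module $V\ot V$. It is well defined
by \eqref{smooth}.

\begin{thm}\label{thm:qva}
These data make $\Vc_c(\g)$ a quantum vertex operator algebra whose classical limit is the affine
vertex algebra $V_c(\g)$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:dense}, it is enough to check the axioms on the coefficients of the matrices
$T_M^+$. We have $Y(\vac,z)=1$ and $Y(f,z)\vac=e^{zD}f$. By \eqref{action}, the operators
$e^{wD}y\,e^{-wD}$ and $\tau_{-w}(y)$ on $V$ coincide for $y\in\Y$. Together with \eqref{R3} and
the Yang--Baxter equation, this gives (a) and (b).

Put $\rho=\rho_M\circ\tau_z$. By \eqref{double} and \eqref{R2},
\[
y\,\Lc_M(z)=\sum\rho(\sigma y_{(3)})\,T_M^+(z)\,\rho(y_{(1)})\,y_{(2)}\,T_M(z)^{-1}
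=\sum\rho(\sigma y_{(3)})\,\Lc_M(z)\,\rho(y_{(2)})\,y_{(1)}.
\]
Therefore
\begin{equation}\label{cov}
y\,Y(f,z)=\sum Y\big(\tau_z(y_{(2)})\cdot f,\,z\big)\,y_{(1)}.
\end{equation}
Applying this to the first tensor factor of $\Rc(w)$ and using \eqref{R1}, we obtain (c).

To prove (d) we first compute $\Sc$. Label the two copies of $V$ by $1$ and $2$. Let $T^+_{M1}$ and
$T^+_{N2}$ be the matrices $T_M^+$ and $T_N^+$, regarded as matrices of vectors in these copies,
and write $R=R_{MN}$. On the vacuum vector, \eqref{doubleT} becomes
$\sum\rho_N(\tau_{-hc}y_{(2)})\,(y_{(1)}\cdot T_N^+)=T_N^+\rho_N(y)$. Apply this identity, for $M$
and for $N$, to the first, the second and both tensor factors of $\Rc$. By \eqref{R1} we get
\begin{align*}
\Rc_{1N}(z+hc)\,R(z)\,T^+_{M1}&=T^+_{M1}\,R(z+hc),\\
R(z)\,\Rc_{M2}(z-hc)\,T^+_{N2}&=T^+_{N2}\,R(z-hc),\\
\Rc_{1N}(z+hc)\,\Sc(z)\,R(z)\,\Rc_{M2}(z-hc)\,T^+_{N2}T^+_{M1}&=T^+_{M1}T^+_{N2}\,R(z).
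\end{align*}
Substitute the second relation into the third and use the first to cancel $\Rc_{1N}(z+hc)$.
The result is
\begin{equation}\label{Sform}
\Sc(z)\big(T^+_{N2}\,R(z-hc)\,T^+_{M1}\big)=R(z)\,T^+_{M1}\,R(z+hc)^{-1}\,T^+_{N2}\,R(z),
\end{equation}
which is the formula used to define $\Sc$ in \cite{ek}.

Now put $z=z_1-z_2$ and
$\Lambda=T_M^+(z_1)\,T_N^+(z_2)\,T_N(z_2)^{-1}\,T_M(z_1)^{-1}$. Relations \eqref{RTTm} and
\eqref{RTT} give
\[
R(z)\,\Lc_M(z_1)\,R(z+hc)^{-1}\,\Lc_N(z_2)\,R(z)=R(z)\,\Lambda,
\]
expanded in nonnegative powers of $z_2$. Exchange the roles of $M$ and $N$ and use \eqref{R3},
\eqref{RTT} and \eqref{RTTp}. This gives
\[
\Lc_N(z_2)\,R(z-hc)\,\Lc_M(z_1)=R(z)\,\Lambda,
\]
expanded in nonnegative powers of $z_1$. Modulo any power of the ideal generated by $h$ and the
parameters, the two expansions agree after multiplication by a power of $z$, which depends only on
$R$. By \eqref{Sform}, this is axiom (d) for $T^+_{N2}R(z-hc)T^+_{M1}$. The operation of inserting
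$R(z-hc)$ between the two matrices is the identity modulo $h$. So it has an inverse whose
entries are power series in $h$ and the parameters over $\CC[z^{-1}]$. Applying the inverse, we
obtain (d) for the coefficients of $T^+_{M1}T^+_{N2}$.

Finally, \eqref{current} implies
$Y(T_W^+(u)f,z)=T_W^+(z+u)\,Y(f,z)\,T_W(z+u)^{-1}$. Subtract $Y(f,z)$, divide by $h$ and
use \eqref{Tcl}. We get
\begin{equation}\label{normal}
Y\big(E^+(u)\bar f,z\big)=E^+(z+u)\,Y(\bar f,z)+Y(\bar f,z)\,E^-(z+u),
\end{equation}
which is the recursion by normally ordered products that defines the fields of $V_c(\g)$.
\end{proof}

By Remark~\ref{rem:rtt}, \eqref{current} and \eqref{Sform}, in the classical types this is the
structure constructed in \cite{ek} and \cite{bjk}.

\subsection{Center of the quantum affine vertex algebra}

Following \cite{jkmy}, the {\em center} of a quantum vertex algebra $V$ is the set of $g\in V$
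such that $Y(f,z)g\in V[[z]]$ for all $f\in V$. The product of two central elements $f$ and $g$ is
the constant term of $Y(f,z)g$.

\begin{prop}
The center of $\Vc_c(\g)$ is the space of invariants $\z(\Vc_c(\g))$, and its product is the
product of $\Y^+$.
\end{prop}

\begin{proof}
If $g$ is invariant, then $Y(f,z)g=(e^{zD}f)\,g$ by \eqref{Ydef}. Conversely, let $g$ be central.
By \eqref{current}, the series $T_W(z)^{-1}g$ has no negative powers of $z$, and so it equals $g$.
Take $W$ nontrivial. The coefficients of $h^{-1}(T_W(z)^{-1}-1)$ are homogeneous, belong to
$\ker\epsilon$, and span $\g[t]$ modulo $h$. They therefore generate $\Y$, and $g$ is invariant.
\end{proof}

We come to the main result.

\begin{thm}\label{thm:main}
Let $\g$ be any simple Lie algebra. The center $\z(\Vc_\cri)$ is a commutative algebra whose
classical limit is the whole Feigin--Frenkel center $\z(\wh\g)$. The elements $D^r\Phi_i$ are
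algebraically independent topological generators:
\[
\z(\Vc_\cri)=\CC\big[D^r\Phi_i\mid i=1,\dots,n,\ r\geqslant0\big][[h]].
\]
The same holds with the $\Phi_i$ replaced by any $n$ central elements whose classical limits have
symbols generating $\CC[\g]^\g$. If $c\ne-\ka$, then the center of $\Vc_c(\g)$ is
$\CC[[h]]\,\vac$.
\end{thm}

\begin{proof}
Commutativity is part of Proposition~\ref{prop:trace}. By Theorem~\ref{thm:lift}, the elements
$D^r\ol\Phi_i\in\z(\wh\g)$ have the symbols $D^rP_i$. By \eqref{jets} and induction on the degree,
they freely generate $\z(\wh\g)$. So the composition
\[
\CC[\phi_i^{(r)}]\longrightarrow\z(\Vc_\cri)/h\,\z(\Vc_\cri)\longrightarrow\z(\wh\g),
\qquad \phi_i^{(r)}\mapsto D^r\ol\Phi_i,
\]
is bijective. The second map is injective, and hence both maps are bijective. It follows that the
homomorphism $\CC[\phi_i^{(r)}][[h]]\to\z(\Vc_\cri)$ with $\phi_i^{(r)}\mapsto D^r\Phi_i$ is an
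isomorphism. This argument uses only the symbols of the $\ol\Phi_i$.

For $c\ne-\ka$ we have $V_c(\g)^{\g[t]}=\CC$ by \cite[Proposition~3.3.3]{f}, and the last claim
follows in the same way.
\end{proof}

\begin{cor}\label{cor:transfer}
The center $\z(\Vc_\cri)$ is the smallest closed saturated submodule of $\Y^+$ which contains the
coefficients of $\tr T_M^+$ for all tensor products $M=W_{i_1}(u_1)\ot\dots\ot W_{i_k}(u_k)$.
\qed
\end{cor}

At the critical level the proof does not use the Feigin--Frenkel theorem. It deduces the first
part of that theorem from \eqref{jets}; cf.~\cite{ir}.

\section{Harish-Chandra isomorphism}
\label{sec:hc}

\subsection{Screening operators}

Write $\log\xi_i(v)=\sum_{r\geqslant0}\eta_{i,r}v^{-r-1}$. The elements $\eta_{i,r}$ freely
generate the subalgebra $\Y'_0=\CC[h][h\xi_{i,r}]$ of $\Y'$. Give $\Y'_0$ the coproduct for which
they are primitive. Its dual, defined in the same way as $\Y^+$, is the algebra
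$\Pi=\Sr(\h_-)[[h]]$, where $\langle\mu[-r-1],\eta_{i,s}\rangle=\delta_{rs}(\mu,\al_i)$ for
$\mu\in\h$. Restriction of functionals defines the {\em Harish-Chandra map}
\[
\chi:\Y^+\to\Pi.
\]
It preserves weights. Its classical limit $\bar\chi$ does not raise degrees, and on symbols it is
the restriction of polynomials from $\g[t]$ to $\h[t]$.

Put $\mu(s)=\sum_{r\geqslant0}\mu[-r-1]s^r$ and $b_{ij}=(\al_i,\al_j)$. Define series in
$\Pi[[u]]$ by
\[
\Ys_i(u)=\exp\Big(\frac1{d_i}\int_{u-hd_i/2}^{u+hd_i/2}\omega_i(s)\,ds\Big),\qquad
\As_i(u)=\exp\Big(\sum_j\frac1{d_j}\int_{u-hb_{ij}/2}^{u+hb_{ij}/2}\omega_j(s)\,ds\Big).
\]
Modulo $h^2$ they equal $1+h\,\omega_i(u)$ and $1+h\,\al_i(u)$. The series $\Ys_i(u)$ is the
character of $\Y_0'$ on the highest vector of $W_i(u)$. The series $\As_i(u)$ is the product of
$\Ys_i(u-hd_i/2)\,\Ys_i(u+hd_i/2)$ and a Laurent monomial in shifts of the $\Ys_j$ with $j\ne i$.

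The trace of an element of $\Y'_0$ is the sum of its eigenvalues. So $\chi(\tr T_M^+)$ is the
$q$-character of $M$. We use two known facts about $q$-characters. They are multiplicative on
tensor products \cite{kn}. Furthermore, for each $i$, the $q$-character of $W_k(u)$ is a polynomial
with integer coefficients in the series
\begin{equation}\label{blocks}
\Ys_j(u')^{\pm1}\quad(j\ne i)\qquad\text{and}\qquad
\Ys_i(u')\big(1+\As_i(u'+hd_i/2)^{-1}\big),
\end{equation}
where $u'\in u+\CC h$. This is proved in \cite{fr} and \cite{fm} for quantum loop algebras, and the
$q$-characters of Yangians are matched with those in \cite[Sec.~7]{gtl}.

There is a unique series $\Ss_i(u)\in1+u\,\Pi[[u]]$ such that
\begin{equation}\label{Sdiff}
\Ss_i(u+hd_i/2)=\As_i(u)\,\Ss_i(u-hd_i/2).
\end{equation}
Indeed, take logarithms and observe that $h^{-1}(e^{hd_i\di_u/2}-e^{-hd_i\di_u/2})$ is the product
of $d_i\di_u$ and an operator which equals $1$ modulo $h$. This also shows that
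$\ol\Ss_i(u)=\exp\int_0^u\al_i^\vee(s)\,ds$.

The coefficients of the series $h^{-1}\log\Ys_j(u)$ are free topological generators of $\Pi$.
So we can define $\CC[[h]]$-linear derivations $Q_i$ of $\Pi$, the {\em screening operators}, by
\[
Q_i\,\Ys_j(u)=h\,\delta_{ij}\,\Ys_i(u)\,\Ss_i(u);
\]
cf.~\cite[Sec.~7]{fr}. Let $\Wc_h\subset\Pi$ be their joint kernel. The classical limits are
\[
\ol Q_i\,\mu(u)=(\mu,\al_i^\vee)\exp\int_0^u\al_i^\vee(s)\,ds.
\]
The joint kernel of the $\ol Q_i$ in $\Sr(\h_-)$ is the classical $\Wc$-algebra $\Wc({}^L\g)$,
which is the algebra of functions on ${}^L\g$-opers on the disk. Its character with respect to
weight is $\prod_i\prod_{r\geqslant m_i}(1-q^r)^{-1}$; see \cite[Secs.~8.1--8.2]{f}.

\begin{thm}\label{thm:hc}
The map $\chi$ restricts to an isomorphism of algebras $\z(\Vc_\cri)\cong\Wc_h$. The classical
limit of $\Wc_h$ is the whole algebra $\Wc({}^L\g)$.
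\end{thm}

\begin{proof}
By \eqref{Sdiff} we have
\[
Q_i\big(\Ys_i(u)\As_i(u+hd_i/2)^{-1}\big)
=-h\,\Ys_i(u)\,\As_i(u+hd_i/2)^{-1}\,\Ss_i(u+hd_i)=-h\,\Ys_i(u)\,\Ss_i(u).
\]
So $Q_i$ annihilates the series \eqref{blocks}. Hence $\chi$ is multiplicative on the coefficients
of the series $\tr T_M^+$ of Corollary~\ref{cor:transfer}, and it maps them to $\Wc_h$. Since
$\Wc_h$ is closed and saturated, that corollary shows that $\chi$ is a homomorphism
$\z(\Vc_\cri)\to\Wc_h$. Modulo $h$ we obtain maps
\begin{equation}\label{compos}
\z(\wh\g)\longrightarrow\Wc_h/h\Wc_h\longrightarrow\Wc({}^L\g),
\end{equation}
the second of which is injective.

The restrictions of the $P_i$ to $\h$ have a nonzero Jacobian. The Jacobian matrix of the
restrictions of the $D^rP_i$ to $\h[t]$ is block triangular, and its diagonal blocks are nonzero
multiples of the Jacobian matrix of the $P_i$. So these restrictions are algebraically independent.
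By considering symbols we see that the composition \eqref{compos} is injective. It preserves
weights, and its source and target have the same character. Therefore both maps in \eqref{compos}
are bijective, and the theorem follows.
\end{proof}

\subsection{Generators in types $C$ and $D$}

We use the standard numbering of the simple roots and the standard coordinates
$\ve_1,\dots,\ve_n$ on $\h$. In type $C_n$ extend the notation for transfer matrices by setting
$\TT_0(u)=1$, $\TT_{n+1}(u)=0$ and $\TT_{2n+2-k}(u)=-\TT_k(u)$.

\begin{prop}
In type $C_n$ the elements
\[
\Psi_m=h^{-2m}\sum_{k=0}^{2n+2}(-1)^k\,k^{2n+1-2m}\,\TT_k(kh/4),\qquad m=1,\dots,n,
\]
belong to $\z(\Vc_\cri)$, and the $D^r\Psi_m$ are its free topological generators.
In type $D_n$ the element $h^{-n}(\TT_n-\TT_{n-1})$ belongs to $\z(\Vc_\cri)$ and can be taken
as the generator $\Phi_i$ corresponding to the Pfaffian.
\end{prop}

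\begin{proof}
In type $C_n$ put $\delta=e^{h\di_u/2}$. By \cite[Lemma~2.2 and Theorem~2.5]{kosy},
\[
\sum_{k=0}^{2n+2}(-1)^k\chi\big(\TT_k(u+kh/4)\big)\,\delta^k
=(1-z_{\bar1}\delta)\cdots(1-z_{\bar n}\delta)\,(1-z_0\delta^2)\,(1-z_n\delta)\cdots(1-z_1\delta).
\]
Here $z_a$ is a ratio of shifts of $\Ys_a(u)$ and $\Ys_{a-1}(u)$, with $\Ys_0=1$, and $z_{\bar a}$
is a ratio of shifts of $\Ys_{a-1}(u)$ and $\Ys_a(u)$. The series $z_0$ is a ratio of two shifts
of $\Ys_n(u)$. Modulo $h^2$ they equal $1+h\ve_a(u)$, $1-h\ve_a(u)$ and $1$, respectively.
So modulo $h^{2n+2}$ the product equals
\[
-2^{-2n}h^{2n+1}\big(\di_u-2\ve_1(u)\big)\cdots\big(\di_u-2\ve_n(u)\big)\,\di_u\,
\big(\di_u+2\ve_n(u)\big)\cdots\big(\di_u+2\ve_1(u)\big).
\]
Compare the coefficients of $\di_u^{2n+1-2m}$ at $u=0$. The image under $\chi$ of the central
element $h^{2m}\Psi_m$ is divisible by $h^{2m}$, and hence $\Psi_m\in\z(\Vc_\cri)$ by
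Theorem~\ref{thm:hc}. The element $\ol\Psi_m$ has weight $2m$. Its symbol of degree $2m$ restricts
on $\h$ to a nonzero multiple of the $m$-th elementary symmetric polynomial in
$\ve_1^2,\dots,\ve_n^2$. These symbols generate $\CC[\g]^\g$, so Theorem~\ref{thm:main} applies.

In type $D_n$ the diagram involution acts on $\Y$ by a Hopf automorphism which exchanges the
half-spin modules $W_{n-1}$ and $W_n$. So it changes the sign of $f=\TT_n-\TT_{n-1}$. Choose the
$P_i$ to be fixed by the involution, except for the Pfaffian, which changes sign. The restriction
of $\pi(f)$ to $\h$ is $\prod_a(e^{\ve_a/2}-e^{-\ve_a/2})$, and in particular $f\ne0$.
Write $f=h^kg$ with $\bar g\ne0$. The symbol of $\bar g$ changes sign under the involution, so by
\eqref{jets} it involves the Pfaffian or its derivatives. Its weight $k$ is therefore at least $n$.
By \eqref{symb}, the symbol of $h^{-n}f$ modulo $h$ restricts to $\ve_1\cdots\ve_n$ on $\h$,
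as required.
\end{proof}

\section{Center of the completed double Yangian}
\label{sec:cdy}

Let $I_p$ be the left ideal of $\DY_c$ generated by the $y_\nu$ of degree at least $p$. Give
$\DY_c$ the topology defined by the left ideals $I_p+h^s\DY_c$, and denote the completion by
$\wt\DY_c$; cf.~\cite[Sec.~4.3]{jkmy}. The classical counterpart of this completion is
$\wt\U_c=\varprojlim\U_c(\wh\g)/\U_c(\wh\g)\,t^p\g[t]$.

\begin{lem}\label{lem:compl}
The completion $\wt\DY_c$ is a topologically free algebra with the classical limit $\wt\U_c$.
For $f\in\Y^+$, formula \eqref{Ydef} defines a series over $\wt\DY_c$ whose coefficient of $z^{-r}$
tends to $0$ as $r\to\infty$. Its classical limit is the field of $\bar f$.
\end{lem}

\begin{proof}
Let $K_p$ be the two-sided ideal of $\Y$ generated by the $y_\nu$ of degree at least $p$. Let
$K'_p$ be the span of the ordered monomials which contain such a generator. Then
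$\Y^+\ot K'_p\subset I_p\subset\Y^+\ot K_p$.

An element $b\in\Y\cap h^{-1}\Y'$ is a linear combination of terms $h^ky^{\bf m}$ with
$|{\bf m}|\leqslant k+1$. If $k<s$ and all factors of $y^{\bf m}$ have degree less than $p$, then
such a term has degree less than $sp$. Hence
\begin{equation}\label{small}
b\in K'_p+h^s\Y\qquad\text{if $b\in\Y\cap h^{-1}\Y'$ is homogeneous and }\deg b\geqslant sp.
\end{equation}
This applies to the commutators $[y_\nu,y_{\nu'}]$. If one of the two generators has degree at
least $sp$, then the commutator is a linear combination of generators of degree at least $sp$,
modulo $hK_p+h^s\Y$. The usual reordering of monomials now gives
$K_{sp}\subset K'_{sp}+hK_p+h^s\Y$. Iterating this inclusion $s$ times, we get
$K_{s^sp}\subset K'_p+h^s\Y$.

So the same topology is defined by the spaces $\Y^+\ot K'_p+h^s\DY_c$, and also by the spaces
$\Y^+\ot K_p+h^s\DY_c$. The first description shows that $\wt\DY_c\cong\wt\U_c[[h]]$ as a module,
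and that a sequence tends to $0$ whenever its product with $h$ does. The second shows that right
multiplication by any element of $\Y$ is continuous.

Let $f\in\Y^+$ and $b=hy_\nu$. In the expression
$bf=\sum f(\sigma(b_{(3)})\arb b_{(1)})\,b_{(2)}$ we may take all $b_{(i)}$ to be homogeneous
elements of $\Y'$. If $\deg b$ is large, then in each term either the first factor is divisible by
a high power of $h$, or \eqref{small} applies to $b_{(2)}$. Thus $y_\nu f\to0$ as
$\deg y_\nu\to\infty$, and right multiplication by $f$ is continuous. The product therefore extends
to $\wt\DY_c$, and it reduces modulo $h$ to the product of $\wt\U_c$.

For the claim about \eqref{Ydef} it is enough to show that $\sum_if(\arb a_{ki})\,b_{ki}\to0$ as
$k\to\infty$. The elements $f$ with this property form a closed saturated submodule. By
\eqref{Rint}, the coefficients of $T_M(z)^{-1}$ are homogeneous elements of $\Y'$. For a fixed
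monomial in the parameters their degree grows with $k$, so they tend to $0$ by \eqref{small}.
Hence the submodule contains the coefficients of all $T_M^+$, and Lemma~\ref{lem:dense} applies.
The derivation of \eqref{normal} is valid in $\wt\DY_c$, which gives the last statement.
\end{proof}

Introduce the completed polynomial algebra
\[
\mathcal Z=\varprojlim_p\ \CC[\phi_{i,r}\mid i=1,\dots,n,\ r\in\ZZ]\big/(\phi_{i,r}\mid r\geqslant p).
\]
Write $Y(\Phi_i,z)=\sum_{r\in\ZZ}\Phi_{i,r}z^{-r-1}$. By the classical theorem
\cite[Sec.~4.3]{f}, the assignment $\phi_{i,r}\mapsto\ol\Phi_{i,r}$ identifies $\mathcal Z$ with
the center of $\wt\U_{-\ka}$, while the center of $\wt\U_c$ is $\CC$ for $c\ne-\ka$.

\begin{thm}\label{thm:dycenter}
The assignment $\phi_{i,r}\mapsto\Phi_{i,r}$ defines an isomorphism of $\mathcal Z[[h]]$ onto the
center of $\wt\DY_{-\ka}$. If $c\ne-\ka$, then the center of $\wt\DY_c$ is $\CC[[h]]$.
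\end{thm}

\begin{proof}
Let $c=-\ka$ and $f\in\z(\Vc_\cri)$. We show that the coefficients of $Y(f,z)$ are central.
Relation \eqref{cov} holds in $\wt\DY_c$ with the same proof, so they commute with $\Y$.
By Corollary~\ref{cor:transfer} and Lemma~\ref{lem:dense}, it remains to check that
$\tr\Lc_M(z)$ commutes with $T_N^+$. Relations \eqref{RTTm} and \eqref{RTTp} give
\begin{equation}\label{last}
R(z)\,\Lc_M(z)\,R(z-h\ka)^{-1}\,T_N^+=T_N^+\,\Lc_M(z).
\end{equation}
Write $\Rc(z)=\sum a\ot b$, and let $\sum a'\ot b'$ be a second copy of this sum. Since
$\tau_{-h\ka}S=S^{-1}$, we have $\Rc(z-h\ka)^{-1}=\sum S^{-1}(a')\ot b'$. Moreover,
\[
\sum S^{-1}(a')\,a\ot bb'=(S^{-1}\ot1)\big(\Rc(z)^{-1}\Rc(z)\big)=1.
\]
Take the trace over $M$ in \eqref{last}. By the cyclic property of the trace the $R$-matrices
cancel, and we obtain $\tr\Lc_M(z)\;T_N^+=T_N^+\,\tr\Lc_M(z)$.

Thus the $\Phi_{i,r}$ are central. They tend to $0$ as $r\to\infty$, and the topology is defined
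by left ideals. So the assignment extends by continuity to a homomorphism from $\mathcal Z[[h]]$
to the center of $\wt\DY_{-\ka}$. This center is closed and saturated, so its classical limit
embeds in the center of $\wt\U_{-\ka}$. By the classical theorem, the homomorphism is bijective
modulo $h$, and hence it is bijective. For $c\ne-\ka$ the same argument applies with $\CC$ in place
of $\mathcal Z$.
\end{proof}

\end{document}
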